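\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage{enumitem}
\setlist[enumerate]{label={\upshape(\roman*)}}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{example}{Example}
\newtheorem*{notation}{Notation}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\rst}{\mathsf{Rst}}
\newcommand{\Triv}{\mathsf{Triv}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
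\newcommand{\cR}{\mathcal R}
\newcommand{\Gri}{\mathfrak G}

\begin{document}

\title{Branch groups with the same finite quotients as the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first Grigorchuk group is not profinitely rigid. There are continuum many just infinite branch $2$-groups of intermediate growth with the same profinite completion, and every finitely generated residually-$2$ group embeds in a $3$-generated just infinite branch group with this completion. Non-rigidity and an embedding theorem are proved for all finitely generated branch $p$-groups of bounded automorphisms, and for the Hanoi Towers group and its dihedral analogues. The new groups have the same closure and the same congruence, branch and rigid kernels as the original ones. The proofs deform generating sets inside permutational wreath products.
\end{abstract}

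\maketitle

\section{Introduction}

Let $G$ be a group of automorphisms of a spherically homogeneous rooted tree $T$. Write $\St_G(n)$ for the pointwise stabiliser of level $n$, and $\rst_G(v)$ for the subgroup that acts trivially outside the subtree at $v$. One calls $G$ a \emph{branch group} if it is transitive on every level and, for every $n$, the product $\rst_G(n)$ of the groups $\rst_G(v)$ over level $n$ has finite index. These groups form one of the classes in the classification of just infinite groups, and they include the best known infinite finitely generated torsion groups and groups of intermediate growth; see \cite{Gri00,BGS03}.

The finite index subgroups, the subgroups $\rst_G(n)$ and the subgroups $\St_G(n)$ define three completions of a branch group, related by epimorphisms
\[
\widehat G\to\widetilde G\to\cl G,
\]
where $\cl G$ is the closure of $G$ in $\Aut(T)$. The kernels of these two maps and of their composite are the \emph{branch}, \emph{rigid} and \emph{congruence kernels}. Computing them is the congruence subgroup problem of Bartholdi, Siegenthaler and Zalesskii \cite{BSZ12}. They are all trivial for the first Grigorchuk group \cite{Gri00}. Pervova found groups with non-trivial branch kernel \cite{Per07}, the Hanoi Towers group $H^{(3)}$ has a rigid kernel of order $4$ \cite{BSZ12}, and Garrido and \v{S}uni\'c showed that its dihedral analogues have infinite rigid kernel \cite{GS23}.

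Solving the congruence subgroup problem tells us what the finite quotients of $G$ are. The next question is how much they say about $G$. A finitely generated residually finite group $G$ is \emph{profinitely rigid} if every finitely generated residually finite group with the same finite quotients, or equivalently the same profinite completion, is isomorphic to $G$.

Several families of branch groups have been designed so as not to be rigid. After the examples of Pyber \cite{Pyb04}, which are not branch, Nekrashevych \cite{Nek14} gave an uncountable family of groups on the binary tree with a common profinite completion, and deduced that word growth is not a profinite invariant. Further families, based on a method of Segal \cite{Seg01}, are due to Nikolov and Segal \cite{NS21} and to Kionke and Schesler \cite{KS23}, who showed that amenability is not a profinite invariant. The latter authors also embedded every finitely generated residually finite group in a finitely generated branch group \cite{KS24}. The constructions in \cite{NS21,KS23,KS24} rely on perfect groups, and a pro-$p$ group has no non-trivial perfect subgroups. As far as we know, the question of rigidity has remained open for the groups that gave rise to the theory, and in particular for the first Grigorchuk group.

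In this paper we show that these groups are not rigid. For the $p$-groups among them, we determine exactly which finitely generated groups can occur inside a finitely generated residually finite group with the same finite quotients.

\subsection*{Main examples: groups of bounded automorphisms}
Call a finitely generated branch group $H\le\Aut(T)$ a \emph{replica} of $G$ if $\cl H=\cl G$ and there is a commutative diagram
\[
\begin{tikzcd}
\widehat H\arrow[r]\arrow[d,"\cong"]&\widetilde H\arrow[r]\arrow[d,"\cong"]&\cl H\arrow[d,equal]\\
\widehat G\arrow[r]&\widetilde G\arrow[r]&\cl G.
\end{tikzcd}
\]
So $H$ has the same finite quotients and the same three kernels as $G$.

Following Sidki \cite{Sid00}, an automorphism of $T$ is \emph{bounded} if the number of its non-trivial sections on level $n$ is bounded independently of $n$. We do not require it to be finite-state. By a $p$-group we mean a group in which every element has order a power of $p$.

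\begin{introtheorem}\label{t:list}
Let $G\le\Aut(T)$ be a finitely generated branch group of bounded automorphisms. Suppose that $G$ is a $p$-group or, more generally, that $\cl G$ is a pro-$p$ group and $G$ is not virtually torsion-free. Then:
\begin{enumerate}
\item Every finitely generated residually-$p$ group $Q$ embeds in a replica of $G$. If $G$ and $Q$ are $p$-groups, the replica can be chosen to be a $p$-group.
\item $G$ has $2^{\aleph_0}$ pairwise non-isomorphic replicas. They can be chosen to be torsion if $G$ is, and of subexponential growth if $G$ is.
\item The replicas in {\upshape(i)} and {\upshape(ii)} can be chosen among the quotients of any given finitely presented group that maps onto $G$. They are just infinite if $G$ is.
\end{enumerate}
\end{introtheorem}

If $G$ is a $p$-group then $\widehat G$ is a pro-$p$ group, so the hypothesis on $Q$ is necessary. The theorem applies, for instance, to the Grigorchuk $2$-groups $G_\omega$ \cite{Gri85} and to the Gupta--Sidki $p$-groups \cite{GS83}. The first Grigorchuk group $\Gri$ is a $3$-generated just infinite branch $2$-group of intermediate growth \cite{Gri80,Gri85,Gri00}, and for it we obtain the following.

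\begin{introcorollary}
There are $2^{\aleph_0}$ pairwise non-isomorphic $3$-generated just infinite branch $2$-groups of intermediate growth with profinite completion $\widehat\Gri$. For a finitely generated group $Q$, the following are equivalent:
\begin{enumerate}
\item $Q$ is residually-$2$;
\item $Q$ embeds in a residually finite group with profinite completion $\widehat\Gri$;
\item $Q$ embeds in a $3$-generated just infinite branch group that has the congruence subgroup property and profinite completion $\widehat\Gri$.
\end{enumerate}
\end{introcorollary}

\begin{example}
Some replica of $\Gri$ contains the kernel of $\mathrm{SL}_3(\ZZ)\to\mathrm{SL}_3(\ZZ/2\ZZ)$, so it has non-abelian free subgroups and an infinite subgroup with property (T). Ershov \cite{Ers11} showed that there are finitely generated residually finite $2$-groups that are not amenable. Hence another replica of $\Gri$ is a non-amenable $2$-group.
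\end{example}

We deduce Theorem~\ref{t:list} from a criterion that involves neither boundedness nor self-similarity. Each replica is a limit of $G$ itself, taken with a changing generating set. Finitely many relations are enough to control the finite quotients up to any given order, so the problem is to change the generators while keeping a given finite set of relations. Let $e$ be a prime or $0$. Roughly speaking, $G$ is \emph{$e$-flexible} if such a change can always be made inside a permutational wreath product $(\ZZ/e\ZZ)\wr G$; see Definition~\ref{d:flexible}.

\begin{introtheorem}\label{t:criterion}
Let $G$ be a finitely generated $e$-flexible branch group, and $V$ a finitely presented group that maps onto $G$.
\begin{enumerate}
\item Let $Q$ be a finitely generated group, which is free if $e=0$ and residually-$p$ if $e=p$. Then $Q$ embeds in a replica of $G$ that is a quotient of $V$. If $e=p$ and both $G$ and $Q$ are $p$-groups, the replica can be chosen to be a $p$-group.
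\item There are $2^{\aleph_0}$ pairwise non-isomorphic replicas of $G$ that are quotients of $V$, are torsion if $G$ is, and have subexponential growth if $G$ has.
\item If $G$ is just infinite, so are all its replicas.
\end{enumerate}
\end{introtheorem}

Limits of marked groups were first studied systematically by Grigorchuk \cite{Gri85}. Limits of a single group under changes of generators, including those of $\Gri$ and of its permutational wreath products, were studied by Bartholdi and Erschler \cite{BE15}. They showed that a free group is such a limit of $\Gri$, so that in general the profinite completion is lost. What we add is a way to keep both the completion and a prescribed subgroup.

The criterion also applies to the Hanoihedral groups of \cite{GS23}, which are not just $p$-groups in disguise: their closures are not pro-$p$, and they lack the congruence subgroup property. There is one such group for every odd $d\ge3$. It is $H^{(3)}$ for $d=3$, and its rigid kernel is infinite for $d\ge5$.

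\begin{introtheorem}\label{t:hanoi}
The Hanoihedral group $D$ of odd degree $d\ge3$ is $0$-flexible, and it is $2$-flexible if $d\ge5$. Hence $D$ has $2^{\aleph_0}$ pairwise non-isomorphic replicas, and a replica with a non-abelian free subgroup. If $d\ge5$, every finitely generated residually-$2$ group embeds in a replica of $D$.
\end{introtheorem}

Section~\ref{sec:2} sets up the general theory and proves Theorem~\ref{t:criterion}. In Section~\ref{sec:3} we verify flexibility for the groups in Theorems~\ref{t:list} and~\ref{t:hanoi}.

%--------------------------------------------------------------
\section{Wreath products and replicas}\label{sec:2}

\subsection{Branch groups}
The vertices of $T$ are the words $x_1\dots x_n$ with $x_i\in X_i$, where each $X_i$ is a finite set with at least two elements. The words of length $n$ form the level $L_n$, those with prefix $v$ form the subtree $T_v$, and the infinite words form the Cantor set $\partial T$. Groups act on the left. The \emph{section} $g|_v$ is defined by $g(vu)=g(v)\,g|_v(u)$. For $v\in L_n$ it is an automorphism of the tree $T^{(n)}$ with alphabets $X_{n+1},X_{n+2},\dots$.

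\begin{notation}
Throughout this section, $G\le\Aut(T)$ is a finitely generated branch group. We put $[x,y]=xyx^{-1}y^{-1}$ and $C_e=\ZZ/e\ZZ$, and write $\nc{\cR}$ for the normal closure of $\cR$. A homomorphism \emph{kills} a set if the set lies in its kernel. A \emph{marking} is an epimorphism $F\to G$, where $F$ is a free group with a fixed finite basis.
\end{notation}

The following facts are standard.

\begin{lemma}\label{l:branch}
Let $v\in T$.
\begin{enumerate}
\item If $N\le\Aut(T)$ is normalised by $\rst_G(v)$ and does not fix $v$, then $N\ge\rst_G(v)'$. In particular, every non-trivial normal subgroup of $G$ contains $\rst_G(n)'$ for all large $n$.
\item The group $\rst_G(v)'$ satisfies no law.
\item The group $\rst_G(v)$ fixes no point of $\partial T_v$.
\item If every $\rst_G(u)$, $u\in T$, has an element of prime order $p$, then every finite $p$-group embeds in $\rst_G(v)'$.
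\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the argument of \cite[Theorem 4]{Gri00}: if $g\in N$ moves $v$ and $a,b\in\rst_G(v)$, then $[a,b]=[[a,g],b]\in N$.

(ii) Otherwise $\rst_G(n)'$ satisfies a law, where $v\in L_n$. Then so does $G$, because $G/\rst_G(n)'$ is virtually abelian. But branch groups satisfy no law \cite{Abe05}.

(iii) The fixed points form a proper closed subset of $\partial T_v$. It is invariant under the stabiliser of $v$, whose orbits in $\partial T_v$ are dense, so it is empty.

(iv) If $t\in\rst_G(v)$ has order $p$ and moves $u$, and $A\le\rst_G(u)$, then $\langle A,t\rangle\cong A\wr C_p$. By induction, every $\rst_G(v)$ contains all iterated wreath products of $C_p$, hence all finite $p$-groups. Finally, a $p$-group $A$ of exponent $p^r$ embeds diagonally in $(A\wr C_{p^r})'$.
\end{proof}

\subsection{Full subgroups and flexibility}
A point $\xi\in\partial T$ is \emph{regular} if every element of $G$ that fixes $\xi$ fixes a neighbourhood of $\xi$ pointwise. Regular points exist by Baire's theorem, since the boundary of the fixed set of each element is nowhere dense. Fix a regular point $\xi$ and let $\Omega=G\xi$, a dense subset of $\partial T$.

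For a group $Z$, let $Z\wr G=Z^{(\Omega)}\rtimes G$ be the restricted permutational wreath product, with projection $\pr\colon Z\wr G\to G$. An element $x$ acts on $\Omega$ through $\pr(x)$. It is determined by $\pr(x)$ and its \emph{labels} $x_\eta\in Z$, $\eta\in\Omega$, almost all trivial, and
\[
(xy)_\eta=x_{y\eta}\,y_\eta .
\]
Let $\delta(z)\in Z^{(\Omega)}$ have label $z$ at $\xi$ and trivial labels elsewhere, and put
\[
\Triv(Z)=\{x\in Z\wr G: x\xi=\xi,\ x_\xi=1\}.
\]
The stabiliser of $\xi$ in $Z\wr G$ is the direct product $\delta(Z)\times\Triv(Z)$.

\begin{definition}
A subgroup $\Delta\le Z\wr G$ is \emph{full} if $\pr(\Delta)=G$ and, for every $z\in Z$, there is $x\in\Delta$ with $x\xi=\xi$ and $x_\xi=z$. A homomorphism to $Z\wr G$ is \emph{full} if its image is.
\end{definition}

Full subgroups are very large. The proof isolates one coordinate by taking commutators, a familiar device in this area (see, for instance, \cite{Seg01,KS23}).

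\begin{lemma}\label{l:full}
Let $Z$ be finitely generated and $\Delta\le Z\wr G$ full. Then $\Delta$ contains the commutator subgroup of $Z^{(\Omega)}\rst_G(m)$ for all large $m$. In particular, $\delta(Z')\le\Delta$.
\end{lemma}

\begin{proof}
Put $\Delta_0=\Delta\cap Z^{(\Omega)}$. We first show that every $z\in Z$ is the label at $\xi$ of an element of $\Delta_0$. Take $x\in\Delta$ fixing $\xi$, with $x_\xi=z$. Choose a prefix $v$ of $\xi$ such that $\pr(x)$ is trivial on $T_v$ and $x_\eta=1$ for all $\eta\ne\xi$ below $v$. By Lemma~\ref{l:branch}(iii) there is $y\in\Delta$ with $\pr(y)\in\rst_G(v)$ and $y\xi\ne\xi$. Then $y^{-1}x^{-1}y\in\Triv(Z)$, and $\pr(x)$ commutes with $\pr(y)$. So $y^{-1}x^{-1}yx$ lies in $\Delta_0$ and has label $z$ at $\xi$.

Now let $x,y\in\Delta_0$, and let $\Sigma$ be a finite subset of $\Omega$ containing $\xi$ and the supports of $x$ and $y$. Choose a level $n$ on which the points of $\Sigma$ have distinct prefixes. Some $g\in\rst_G(n)$ fixes $\xi$ and moves all other points of $\Sigma$, so that $g\Sigma\cap\Sigma=\{\xi\}$. Take $h\in\Delta$ with $\pr(h)=g$. By the previous paragraph we may assume $h_\xi=1$. Then $[x,hyh^{-1}]=\delta([x_\xi,y_\xi])$. Hence $\delta(Z')\le\Delta$ and, by conjugation, $(Z')^{(\Omega)}\le\Delta$.

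Factoring out $(Z')^{(\Omega)}$, we may assume that $Z$ is abelian. Then $G$ normalises $\Delta_0$. Take finitely many elements $x\in\Delta_0$ whose labels at $\xi$ generate $Z$. Let $v\in L_m$ be a prefix of $\xi$ so long that no other point of their supports lies below $v$, and put $R=\rst_G(m)$. For each of these $x$ and each $h\in\rst_G(v)$ we have $[h,\delta(x_\xi)]=[h,x]\in\Delta_0$. The other direct factors of $R$ centralise $\delta(Z)$, so $[R,\delta(Z)]\le\Delta_0$. Conjugating by $G$ gives $[R,Z^{(\Omega)}]\le\Delta_0$. Modulo this subgroup, $Z^{(\Omega)}$ is central in $P=Z^{(\Omega)}R$. As $P=Z^{(\Omega)}(\Delta\cap P)$, it follows that $P'\le\Delta$.
\end{proof}

Let $\pi\colon F\to G$ be a marking, and let $F$ act on $T$ and $\Omega$ through $\pi$. A \emph{lift} of $\pi$ is a homomorphism $\beta\colon F\to Z\wr G$ with $\pr\beta=\pi$. The \emph{Schreier graph} on $\Omega$ has an edge from $\eta$ to $s\eta$ for each $\eta\in\Omega$ and each basis element $s$. To give a lift is to label these edges by elements $\beta(s)_\eta$ of $Z$, almost all trivial. Then $\beta(w)_\eta$ is the product, from right to left, of the labels along the path that starts at $\eta$ and spells $w$, with labels inverted on edges crossed backwards.

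\begin{definition}\label{d:flexible}
Let $e$ be a prime or $0$. The group $G$ is \emph{$e$-flexible} if, for some choice of the regular point $\xi$, the following hold.
\begin{enumerate}[label={\upshape(F\arabic*)}]
\item For every marking $\pi$ and every finite $\cP\subseteq\ker\pi$, there is a full lift of $\pi$ to $C_e\wr G$ that kills $\cP$.
\item If $e\ne0$, every $\rst_G(v)$ has an element of order $e$.
\end{enumerate}
\end{definition}

It is enough to check (F1) for one marking $\pi\colon F\to G$. Indeed, any other marking has the form $\pi\mu$ with $\mu\colon F_1\to F$, and each basis element $s$ of $F$ lies in $\mu(F_1)r_s$ for some $r_s\in\ker\pi$. If a full lift $\beta$ of $\pi$ kills $\mu(\cP)$ and all $r_s$, then $\beta\mu$ is a lift of $\pi\mu$ with the same image, and it kills $\cP$.

From now until the end of the section, we assume that $G$ is $e$-flexible.

\begin{lemma}\label{l:transplant}
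Let $\pi\colon F\to G$ be a marking, $\cP\subseteq\ker\pi$ a finite set, and $E\subseteq F$ a finite set of elements fixing $\xi$. Let $Y=\langle y_1,\dots,y_k\rangle$, where $y_i^e=1$ for all $i$. Then there is a full lift $\beta$ of $\pi$ to $Y\wr G$ that kills $\cP$ and satisfies $\beta(E)\subseteq\Triv(Y)$.
\end{lemma}

\begin{proof}
Take a lift to $C_e\wr G$ as in (F1), and call its labels \emph{weights}. Let $B$ be the subgraph of the Schreier graph induced on a ball of radius $r$ about $\xi$. For large $r$ it contains a closed path at $\xi$ of total weight $1$, all edges of non-zero weight, and all closed paths that spell a word of $\cP$ and use such an edge.

Since $\xi$ is regular, every $\eta\in\Omega$ close enough to $\xi$ in $\partial T$ is fixed by exactly the same words of length at most $2r+1$ as $\xi$. The ball of radius $r$ about such an $\eta$ is a copy of $B$. There are infinitely many such $\eta$, so there is a copy of $B$ disjoint from any given finite set.

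Choose successively copies $B_1,\dots,B_k$ and paths $\gamma_1,\dots,\gamma_k$ as follows. The copy $B_i$ avoids $\xi$, the closed paths at $\xi$ that spell the words of $E$, and all $B_j$ and $\gamma_j$ with $j<i$. The path $\gamma_i$ runs from $\xi$ to the centre of $B_i$, and stays in $B_i$ once it has reached $B_i$. Give the label $y_i^a$ to each edge of $B_i$ that is the copy of an edge of weight $a$, and the trivial label to all edges outside the $B_i$. This defines a lift $\beta$ with $\beta(E)\subseteq\Triv(Y)$.

A closed path that spells a word of $\cP$ and uses a non-trivially labelled edge of $B_i$ is the copy of such a path in $B$. So $\beta$ kills $\cP$. The label of $\gamma_i$ has the form $y_i^ah$ with $h\in\langle y_1,\dots,y_{i-1}\rangle$. Following $\gamma_i$, then the copy of the path of weight $1$, then $\gamma_i$ backwards, we obtain a closed path at $\xi$ with label $h^{-1}y_ih$. By induction on $i$, these labels generate $Y$.
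\end{proof}

\subsection{Changing the generators}
If $e=0$, let $\cQ$ be the class of finitely generated free groups. If $e=p$, let $\cQ$ be either the class of finitely generated residually-$p$ groups, or the class of finitely generated residually finite $p$-groups.

\begin{lemma}\label{l:class}
Let $Z\in\cQ$.
\begin{enumerate}
\item $Z$ embeds in $Y''$ for some $Y\in\cQ$ that is generated by finitely many elements $y$ with $y^e=1$.
\item For every $v\in T$ and $1\ne q\in Z$ there is a homomorphism $\rho\colon Z\to\rst_G(v)'$ with $\rho(q)\ne1$, whose image is finite if $e\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (ii) follows from Lemma~\ref{l:branch}(ii) if $e=0$, and from (F2) and Lemma~\ref{l:branch}(iv) otherwise. If $e=0$, item (i) holds with $Y$ free of rank $2$. So let $e=p$.

We claim that every $A\in\cQ$ embeds in $A_1'$ for some $A_1\in\cQ$. For the class of $p$-groups, embed $A$ diagonally in $A_1=A\wr C_{p^r}$, where $p^r$ is the exponent of $A/A'$. For the other class we use the construction of B.~H. and H.~Neumann \cite{NN59}. In the unrestricted wreath product $A^{\ZZ}\rtimes\langle t\rangle$, let $A_1$ be generated by the shift $t$ and the functions $f_a(n)=a^n$, where $a$ runs through a finite generating set of $A$. The commutator $[f_a,t]$ is the constant function $a$, so $A$ embeds in $A_1'$. If $A/N$ is a finite $p$-group of exponent dividing $p^r$, then all functions in $A_1$ have period $p^r$ modulo $N$. This gives homomorphisms $A_1\to(A/N)\wr C_{p^r}$, which together separate the elements of $A_1$. The claim follows.

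Applying the claim three times, embed $Z$ in $A'''$ with $A\in\cQ$. Let $\Sigma$ be a finite symmetric generating set of $A$ containing $1$. Let $Y\le A\wr C_p$ be generated by the conjugates of the generator of $C_p$ by the elements $(a,1,\dots,1)$ with $a\in\Sigma^2$. Then $Y\in\cQ$, and $Y$ contains $c_a=(a,a^{-1},1,\dots,1)$ for $a\in\Sigma^2$. So it contains
\[
c_ac_bc_{ab}^{-1}=(1,[a^{-1},b^{-1}],1,\dots,1)\qquad(a,b\in\Sigma).
\]
Conjugating by the $c_a$, we see that $Y$ contains a copy of $A'$. Hence $Z$ embeds in $Y''$.
\end{proof}

\begin{lemma}\label{l:open}
Let $\Lambda$ be a finitely generated group, $K$ a normal subgroup and $\Gamma$ a finitely generated subgroup. Suppose that $\Lambda_1'\le\Gamma K$ for some subgroup $\Lambda_1\ge K$ of finite index in $\Lambda$. Then $K\le\Gamma\nc{\mathcal S}$ for some finite $\mathcal S\subseteq K$.
\end{lemma}

\begin{proof}
The groups $\Lambda_1$ and $\Gamma_1=\Gamma\cap\Lambda_1$ have finite symmetric generating sets, and $\Lambda_1'\le\Gamma_1K$. Choose a finite $\mathcal S\subseteq K$ such that $\Gamma_1\nc{\mathcal S}$ contains the commutators of the generators of $\Lambda_1$, and the conjugates of the generators of $\Gamma_1$ by those of $\Lambda_1$. Then $\Gamma_1\nc{\mathcal S}$ is normal in $\Lambda_1$, with finitely generated abelian quotient. The image of $K$ in this quotient is finitely generated, and we add preimages in $K$ of its generators to $\mathcal S$.
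\end{proof}

Fix a marking $\pi\colon F\to G$, a finite set $\cR_0\subseteq\ker\pi$ and a non-trivial group $Q\in\cQ$. By Lemmas~\ref{l:class} and~\ref{l:transplant}, there are $Z_0\in\cQ$ with $Q\le Z_0''$ and a full lift $\alpha_0\colon F\to Z_0\wr G$ of $\pi$ that kills $\cR_0$. By Lemma~\ref{l:full}, its image contains $\delta(Q)$. So there are a finitely generated subgroup $J\le F$ and an epimorphism $\chi\colon J\to Q$ such that
\[
\alpha_0(w)=\delta(\chi(w))\qquad(w\in J).
\]
If $e=0$, we choose $J$ so that $\chi$ is an isomorphism. The group $J$ and the map $\chi$ now stay fixed.

\begin{definition}
A \emph{stage} is a pair $(Z,\alpha)$, where $Q\le Z\in\cQ$ and $\alpha\colon F\to Z\wr G$ is a full homomorphism, such that
\[
\alpha(w)=\delta(\chi(w))\,\sigma(w)\qquad(w\in J)
\]
for a homomorphism $\sigma\colon J\to\Triv(Z)$ that kills $\ker\chi$, and has finite image if $e\ne0$.
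\end{definition}

We call $(Z_0,\alpha_0)$ the \emph{initial stage}. For any stage, $\pr\alpha$ is a marking, in general different from $\pi$. The next proposition is the heart of the construction. Item (iii) makes one more element of $Q$ act non-trivially on the tree, and item (iv) will remove unwanted finite quotients.

\begin{proposition}\label{p:step}
Let $(Z,\alpha)$ be a stage, let $\cR\subseteq\ker\alpha$ and $\cP\subseteq\ker\pi$ be finite sets, let $U\trianglelefteq G$ have finite index, and let $1\ne q\in Q$. There is a stage $(Y,\alpha^+)$ such that:
\begin{enumerate}
\item $\alpha^+$ kills $\cR$;
\item the markings $\pr\alpha^+$ and $\pr\alpha$ agree modulo $U$;
\item $\pr\alpha^+(w)\ne1$ for all $w\in\chi^{-1}(q)$;
\item $\alpha^+(F)=\beta(F)$ for some lift $\beta\colon F\to Y\wr G$ of $\pi$ that kills $\cP$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{l:full} and~\ref{l:branch}(i), we can choose $R=\rst_G(m)$ such that
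\[
(Z^{(\Omega)}R)'\le\alpha(F)\qquad\text{and}\qquad R'\le U.
\]
Put $F_R=\pi^{-1}(R)$. Throughout the proof, $F$ acts on $T$ and $\Omega$ through $\pi$.

\smallskip
\emph{Step 1: retaining finitely many relations of $Z\wr G$.}
Let $\Lambda=F\ast Z$, and let $\phi\colon\Lambda\to Z\wr G$ be the epimorphism given by $\pi$ on $F$ and by $\delta$ on $Z$. Choose a homomorphism $\lambda\colon F\to\Lambda$ with $\phi\lambda=\alpha$.

For $W\subseteq F$, let $W_0$ be the set of elements of $W$ that fix $\xi$, and $W_1=W\setminus W_0$. Define subgroups of $\Lambda$ by
\[
M_W=\langle W_0,\ gZg^{-1}: g\in W_1\rangle,\qquad N_W=\nc{(W\cap\ker\pi)\cup[Z,M_W]}.
\]
Then $\phi(M_F)=\Triv(Z)$, and the usual presentation of a permutational wreath product says that $\ker\phi=N_F$. As $J$ is free, there is a homomorphism $\tilde\sigma\colon J\to M_F$ with $\phi\tilde\sigma=\sigma$. The groups $M_F$ and $N_F$ are the directed unions of the $M_W$ and $N_W$ with $W$ finite. So there is a finite $W$ such that:
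\begin{enumerate}[label={\upshape(\alph*)}]
\item $\lambda(\cR)\subseteq N_W$;
\item $\lambda(F)N_W=\phi^{-1}(\alpha(F))$;
\item $\tilde\sigma(J)\le M_W$, and $\lambda(w)\equiv\chi(w)\tilde\sigma(w)$ modulo $N_W$ for all $w\in J$;
\item if $e\ne0$, then $\tilde\sigma(\ker\sigma)\le N_W$.
\end{enumerate}
For (b), apply Lemma~\ref{l:open} with $K=\ker\phi$, $\Gamma=\lambda(F)$ and $\Lambda_1=\phi^{-1}(Z^{(\Omega)}R)$. In (c) it suffices to treat generators of $J$, because $Z$ and $M_W$ commute modulo $N_W$. In (d) the group $\ker\sigma$ has finite index in $J$, so it is finitely generated.

\smallskip
\emph{Step 2: choosing $\beta$.}
As $\xi$ is regular, it has a prefix $u$ of length at least $m$ such that $W_0$ fixes $T_u$ pointwise and every element of $W_1$ moves $u$. Let $v$ be a child of $u$ that is not a prefix of $\xi$. Take $Y$ with $Z\le Y''$, and $\rho\colon Z\to\rst_G(v)'\le R'$ with $\rho(q)\neq1$, as in Lemma~\ref{l:class}. Let $z_1,\dots,z_k$ generate $Z$, freely if $e=0$, and choose $w_i\in F_R'$ with $\pi(w_i)=\rho(z_i)$.

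By the choice of $u$ and $v$, the finite set
\[
E=W_0\cup\{w_1,\dots,w_k\}\cup\{gw_ig^{-1},\ g^{-1}w_ig: g\in W_1,\ 1\le i\le k\}
\]
fixes $\xi$, and $\ker\pi$ contains the words
\begin{equation}\label{e:comm}
[w_i,g]\quad(g\in W_0),\qquad [w_i,gw_jg^{-1}]\quad(g\in W_1).
\end{equation}
Enlarge $\cP$ to contain these words and $W\cap\ker\pi$. If $e\ne0$, add also the words $r(w_1,\dots,w_k)$, where $r$ runs through a finite set of defining relators of the finite group $\rho(Z)$ on the generators $\rho(z_i)$. Let $\beta\colon F\to Y\wr G$ be the full lift that Lemma~\ref{l:transplant} provides for $\cP$ and $E$.

The assignment $z_i\mapsto\beta(w_i)$ now defines a homomorphism $\tau\colon Z\to\Triv(Y)$ with $\pr\tau=\rho$, whose image is finite if $e\ne0$. Since $\Triv(Y)$ centralises $\delta(Y)$, we obtain a homomorphism
\[
\theta\colon\Lambda\to Y\wr G,\qquad \theta|_F=\beta,\qquad \theta(z)=\delta(z)\tau(z)\quad(z\in Z).
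\]
Put $\alpha^+=\theta\lambda$.

\smallskip
\emph{Step 3: $\theta$ kills $N_W$.}
It kills $W\cap\ker\pi\subseteq\cP$. For the remaining relators, it suffices to show that $\theta(M_W)$ lies in $\Triv(Y)$ and centralises $\tau(Z)$.

If $g\in W_0$, then $\beta(g)$ has both properties, by the choice of $E$ and by \eqref{e:comm}. If $g\in W_1$, then
\[
\theta(gz_jg^{-1})=\beta(g)\delta(z_j)\beta(g)^{-1}\cdot\beta(gw_jg^{-1}).
\]
The second factor has both properties, for the same reasons. The first factor is an element of $Y^{(\Omega)}$ supported at $g\xi\ne\xi$, so it lies in $\Triv(Y)$. It commutes with each $\beta(w_i)$, because $\beta(g^{-1}w_ig)\in\Triv(Y)$ commutes with $\delta(z_j)$.

\smallskip
\emph{Step 4: properties of $\alpha^+$.}
Item (i) follows from (a) and Step 3. The maps $\pr\theta$ and $\pr\phi$ agree on $F$, while on $Z$ the first is $\rho$ and the second is trivial. As $\rho(Z)\le U$, this gives (ii).

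For (iv), note that $\beta(F_R)=\beta(F)\cap\pr^{-1}(R)$ contains $\delta(Y')$, by Lemma~\ref{l:full}. So $\beta(F_R)'$ contains $\delta(Z)$. It contains $\tau(Z)$ as well, since $w_i\in F_R'$, and it is normal in $\beta(F)$. Therefore
\[
\theta(\Lambda)=\beta(F)\qquad\text{and}\qquad\theta(\nc{Z})\le\beta(F_R)'.
\]
By (b) and Step 3, $\alpha^+(F)$ is the image under $\theta$ of $\phi^{-1}(\alpha(F))$. The latter group contains $F_R'$, so $\theta(\nc Z)\le\alpha^+(F)$. Also $\Lambda=\phi^{-1}(\alpha(F))\nc Z$, because $\alpha(F)$ projects onto $G$. Thus $\alpha^+(F)=\theta(\Lambda)=\beta(F)$. In particular, $\alpha^+$ is full.

By (c) and Step 3, for $w\in J$ we have
\[
\alpha^+(w)=\delta(\chi(w))\,\sigma^+(w),\qquad\text{where}\quad\sigma^+(w)=\tau(\chi(w))\,\theta(\tilde\sigma(w))\in\Triv(Y).
\]
The map $\sigma^+$ is a homomorphism, as the product $\delta(Y)\times\Triv(Y)$ is direct. If $e=0$, then $\ker\chi=1$. If $e\ne0$, then by (d) the map $\sigma^+$ kills $\ker\sigma\cap\ker(\tau\chi)$, which contains $\ker\chi$ and has finite index in $J$. So $(Y,\alpha^+)$ is a stage.

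Finally, $\pr\theta(M_W)$ fixes $T_u$ pointwise. So if $\chi(w)=q$, then $\pr\alpha^+(w)$ acts on $T_u$ as $\rho(q)$ does. This proves (iii).
\end{proof}

\subsection{Limits, completions and kernels}
We now identify the finite amount of information that has to be kept at each step.

\begin{definition}
An epimorphism $\kappa\colon\Gamma\to G$, with $\Gamma$ finitely generated, is an \emph{$n$-cover} if:
\begin{enumerate}[label={\upshape(C\arabic*)}]
\item every homomorphism from $\Gamma$ to a group of order at most $n$ factors through $\kappa$;
\item $\kappa^{-1}(\rst_G(n))$ is generated by pairwise commuting, finitely generated subgroups $A_v$, $v\in L_n$, such that $\kappa(A_v)=\rst_G(v)$ and $gA_vg^{-1}=A_{\kappa(g)v}$ for all $g\in\Gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:cover}
The identity map of $G$ is an $n$-cover. If an $n$-cover factors as $\Gamma\twoheadrightarrow\Gamma_1\to G$, then $\Gamma_1\to G$ is an $n$-cover. If $F/N\to G$ is an $n$-cover, then so is $F/\nc\cR\to G$ for all sufficiently large finite $\cR\subseteq N$.
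\end{lemma}

\begin{proof}
Each $\rst_G(v)$ is finitely generated, being a direct factor of a subgroup of finite index. This gives the first statement, and the second is immediate.

For the third, there are up to isomorphism only finitely many homomorphisms from $F$ to groups of order at most $n$. For each one that does not kill $N$, put in $\cR$ an element of $N$ that it does not kill. This ensures (C1). Next, lift finite generating sets of the $A_v$ to $F$. Condition (C2) follows from finitely many relations. They say that generators of distinct $A_v$ commute, that their conjugates by basis elements and inverses of basis elements lie in the correct subgroups, and that the finitely many generators of the preimage of $\rst_G(n)$ in $F$ are words in them.
\end{proof}

\begin{definition}
An \emph{$n$-approximation} is a triple $(\kappa,\cR,U)$, consisting of a marking $\kappa\colon F\to G$, a finite set $\cR\subseteq\ker\kappa$ and a normal subgroup $U$ of finite index in $G$, such that:
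\begin{enumerate}[label={\upshape(A\arabic*)}]
\item the map $F/\nc\cR\to G$ induced by $\kappa$ is an $n$-cover;
\item $U$ lies in $\rst_G(n)$ and in every normal subgroup of index at most $n$;
\item $U\le\St_G(\ell)$ for some $\ell>n$ with the following two properties. Every $\rst_G(v)$ with $v\in L_n$ acts non-trivially on $L_\ell$. For all $w\in F$ and $v\in T$ of length at most $n$, if $\kappa(w)$ fixes $T_v\cap L_\ell$ pointwise, then it fixes $T_v$ pointwise.
\end{enumerate}
\end{definition}

Given $\kappa$, conditions (A2) and (A3) hold for all sufficiently small $U$.

\begin{proposition}\label{p:limit}
For $n\ge1$, let $(\kappa_n,\cR_n,U_n)$ be an $n$-approximation, with the same $F$ for all $n$. Suppose that $\cR_n\subseteq\cR_{n+1}$, that $U_{n+1}\le U_n$, and that $\kappa_{n+1}$ agrees with $\kappa_n$ modulo $U_n$. Then the $\kappa_n$ converge pointwise to a homomorphism $\kappa\colon F\to\Aut(T)$, and:
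\begin{enumerate}
\item $\kappa$ kills every $\cR_n$;
\item if $w$ has length at most $n$ and $\kappa_n(w)\ne1$, then $\kappa(w)\ne1$;
\item $H=\kappa(F)$ is a replica of $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (A2), the $\kappa_n$ converge to a homomorphism $\hat\kappa\colon F\to\widehat G$ with dense image. Let $\kappa$ be its composite with $\widehat G\to\cl G$. Then (i) holds and $\cl H=\cl G$, so $H$ is level-transitive. From (A3) we get:
\begin{equation}\label{e:star}
\text{if $|w|,|v|\le n$ and $\kappa(w)$ fixes $T_v$ pointwise, then so does $\kappa_n(w)$.}
\end{equation}
Taking $v$ to be the root gives (ii). It also shows that $\kappa(w)=1$ implies $\kappa_n(w)=1$ for all large $n$. So $\ker\kappa=\ker\hat\kappa$, and $\hat\kappa$ induces a dense embedding $H\to\widehat G$ that lifts the inclusion $H\le\cl G$.

Let $f$ be a homomorphism from $H$ to a group of order $n$. Then $f\kappa$ kills $\cR_n$, so by (C1) it equals $f_0\kappa_n$ for a homomorphism $f_0$ defined on $G$. By (A2), $f_0$ kills $U_n$. Hence the continuous extension of $f_0$ to $\widehat G$ restricts to $f$ on $H$. It follows that the embedding induces an isomorphism $\widehat H\to\widehat G$.

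Fix $n$, and let $H_n$ be the intersection of $H$ with the closure of $\rst_G(n)$ in $\widehat G$. It remains to prove that $\rst_H(n)=H_n$. This will show that $H$ is a branch group, and that our isomorphism descends to $\widetilde H\to\widetilde G$. By (A2), for any $j\ge n$ we have $\kappa(w)\in H_n$ if and only if $\kappa_j(w)\in\rst_G(n)$.

If $v\in L_n$ and $\kappa(w)\in\rst_H(v)$, then \eqref{e:star} shows that $\kappa_j(w)\in\rst_G(v)$ for large $j$. So $\rst_H(n)\le H_n$.

Conversely, let $H_v$ be the image in $H$ of the subgroup $A_v\le F/\nc{\cR_n}$ given by (C2). The groups $H_v$, $v\in L_n$, generate $H_n$, commute pairwise, fix $L_n$ pointwise and satisfy $hH_vh^{-1}=H_{hv}$. Their closures $\cl{H_v}$ in $\Aut(T)$ are normalised by the closure of $\St_H(n)$, which contains $\rst_G(n)$.

Suppose that $H_v$ moves a vertex $x\in T_u$, where $u\in L_n$ and $u\ne v$. By (A3), $H_u$ moves some vertex of $T_u$. It is normalised by the stabiliser of $u$ in $H$, so it fixes no sufficiently deep vertex of $T_u$. Thus some descendant $y$ of $x$ is fixed neither by $H_u$ nor by $H_v$. By Lemma~\ref{l:branch}(i), $\rst_G(y)'$ lies in $\cl{H_u}\cap\cl{H_v}$. This intersection is abelian, which contradicts Lemma~\ref{l:branch}(ii). Hence $H_v\le\rst_H(v)$, and $H_n\le\rst_H(n)$.
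\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Write $V=F/\nc{\cR_0}$ with $\cR_0$ finite, and let $\pi\colon F\to G$ be the resulting marking. Put $U_0=G$.

(i) We may assume $Q\ne1$. If $e=p$, take for $\cQ$ the class of $p$-groups when $G$ and $Q$ are $p$-groups, and the other class otherwise. Let $q_1,q_2,\dots$ be a sequence of non-trivial elements of $Q$ in which each of them occurs infinitely often. By Lemma~\ref{l:cover}, there are finite sets $\cP_n\subseteq\ker\pi$ such that $\pi$ induces an $n$-cover $F/\nc{\cP_n}\to G$.

Begin with the initial stage $(Z_0,\alpha_0)$. For $n\ge1$, apply Proposition~\ref{p:step} to $(Z_{n-1},\alpha_{n-1})$, $\cR_{n-1}$, $\cP_n$, $U_{n-1}$ and $q_n$. Call the resulting stage $(Z_n,\alpha_n)$ and put $\kappa_n=\pr\alpha_n$. By item (iv) of that proposition and Lemma~\ref{l:cover}, the map $\pr\colon\alpha_n(F)\to G$ is an $n$-cover. Using the lemma again, choose an $n$-approximation $(\kappa_n,\cR_n,U_n)$ with
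\[
\cR_{n-1}\subseteq\cR_n\subseteq\ker\alpha_n\qquad\text{and}\qquad U_n\le U_{n-1}.
\]
In the case of $p$-groups, $Z_n\wr G$ is a $p$-group, and we include in $\cR_n$ a relator $w^{p^k}$ for every word $w$ of length at most $n$.

Proposition~\ref{p:limit} gives a replica $H=\kappa(F)$. It is a quotient of $V$, and it is a $p$-group in the case just mentioned. Every $\alpha_n$ kills $\ker\chi$, hence so does $\kappa$. If $w\in J\setminus\ker\chi$, choose $n\ge|w|$ with $q_n=\chi(w)$. Then $\kappa_n(w)\ne1$, so $\kappa(w)\ne1$. Therefore $\kappa(J)\cong Q$.

(ii) Let $\kappa\colon F\to G$ be any marking, $\cR\subseteq\ker\kappa$ a finite set, and $U\trianglelefteq G$ of finite index. Form the initial stage for $\kappa$, $\cR$ and $Q=C_e$, and apply Proposition~\ref{p:step} once. Since $\kappa$ kills $J$, we obtain a word $w\in\ker\kappa$ and a marking $\kappa^+$ that kills $\cR$, agrees with $\kappa$ modulo $U$, and has $\kappa^+(w)\ne1$.

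So for any $n$, by Lemma~\ref{l:cover}, the triple $(\kappa,\cR,U)$ can be followed by two $n$-approximations, with relators containing $\cR$ and subgroup contained in $U$. The first has marking $\kappa$, and has $w$ among its relators. The second has marking $\kappa^+$, and its subgroup lies in a level stabiliser that does not contain $\kappa^+(w)$.

Starting from $(\pi,\cR_0,U_0)$, we build in this way a binary tree with $n$-approximations at depth $n$. By Proposition~\ref{p:limit}, each infinite branch gives an epimorphism from $F$ onto a replica. Distinct branches give distinct kernels, as the word $w$ chosen where they part shows. A countable group receives only countably many homomorphisms from $F$, so there are $2^{\aleph_0}$ isomorphism types.

At depth $n$ we are free to add finitely many further relators of the current marking. If $G$ is torsion, add a positive power of every word of length at most $n$. If $G$ has subexponential growth, choose $r\ge1$ such that the ball of radius $r$ for the current marking has at most $2^{r/n}$ elements, and add all its relators of length at most $2r$. In the first case the limits are torsion. In the second, by submultiplicativity, their exponential growth rate is at most $2^{1/n}$ for every $n$.

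(iii) If $G$ is just infinite, then $\rst_G(n)$ has finite abelianisation. For a replica $H$, the finitely generated group $\rst_H(n)$ has the same profinite completion as $\rst_G(n)$, so it too has finite abelianisation. By Lemma~\ref{l:branch}(i), applied to $H$, every non-trivial normal subgroup of $H$ has finite index.
\end{proof}

%--------------------------------------------------------------
\section{Two families of flexible groups}\label{sec:3}

We now prove Theorems~\ref{t:list} and~\ref{t:hanoi}. In view of Theorem~\ref{t:criterion}, only flexibility has to be checked.

\subsection{Finitely presented covers of bounded groups}
Let $G$ be as in Theorem~\ref{t:list}. Fix a marking $\pi\colon F\to G$ and a finite set $\cP\subseteq\ker\pi$, and put $V=F/\nc\cP$.

Let $\Sigma_n$ be the Schreier graph on $L_n$, with a $2$-cell attached along every closed path that spells a word of $\cP$. It is connected, and its fundamental group at $v$ is the stabiliser $V_v$. A path $\gamma$ that starts at $v$ and spells $w$ has a \emph{section} $s(\gamma)=\pi(w)|_v\in\Aut(T^{(n)})$. This is the product of the sections of its edges, and it is trivial if $\gamma$ bounds a $2$-cell.

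Call an edge \emph{active} if its section is non-trivial. Let $\Theta_n$ be the smallest subcomplex that contains all active edges and all $2$-cells with an active edge in their boundary. The generators of $G$ are bounded, and each edge lies on at most $\sum_{r\in\cP}|r|$ cells. So there is a constant $b$ such that
\begin{equation}\label{e:b}
\text{$\Theta_n$ has at most $b$ edges, for every $n$.}
\end{equation}

The following lemma is in the spirit of the results of Benli, Grigorchuk and de la Harpe \cite{BGH13} on finitely presented covers of contracting groups.

\begin{lemma}\label{l:split}
For some $n$ and $v\in L_n$, the section map $V_v\to\Aut(T^{(n)})$ factors through an epimorphism $V_v\to M_1\ast M_2$, where $M_1$ and $M_2$ are non-trivial residually-$p$ groups, not both of order $2$.
\end{lemma}

\begin{proof}
Fix $n$ and $v\in L_n$ for the moment. Choose a vertex $v_i$ in each component $\Theta_{n,i}$ of $\Theta_n$, $1\le i\le k$, and let $A_i$ be the group of sections of closed paths in $\Theta_{n,i}$ at $v_i$. Since $\cl G$ is pro-$p$, each $A_i$ is residually-$p$.

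Call two vertices of $\Theta_n$ equivalent if they are joined by a path of inactive edges of $\Theta_n$. For each class $c$ in $\Theta_{n,i}$, choose a path in $\Theta_{n,i}$ from $v_i$ to a vertex of $c$, and let $h_c$ be its section. Every vertex of $c$ is then the end of such a path with section $h_c$. Let $\Phi$ be the free group on symbols $t_c$, one for each class, and put
\[
\Pi=A_1\ast\dots\ast A_k\ast\Phi.
\]
Free products of residually-$p$ groups are residually-$p$ \cite{Gru57}, so $\Pi$ is. Let $\ev\colon\Pi\to\Aut(T^{(n)})$ be the inclusion on each $A_i$, with $\ev(t_c)=h_c$.

To an edge $\varepsilon$ of $\Theta_{n,i}$ from class $c$ to class $c'$, assign
\[
\mu(\varepsilon)=t_{c'}\cdot\bigl(h_{c'}^{-1}s(\varepsilon)h_c\bigr)\cdot t_c^{-1}\in\Pi,
\]
where the middle factor is taken in $A_i$. Put $\mu(\varepsilon)=1$ for edges outside $\Theta_n$, and extend $\mu$ to paths. Then $\ev\mu=s$, and $\mu$ is trivial on all inactive edges. Along a closed path in $\Theta_n$ with trivial section, the product of the $\mu(\varepsilon)$ telescopes to $1$. So $\mu$ is trivial on the boundary of every $2$-cell, and it defines a homomorphism $V_v\to\Pi$ through which the section map factors. Let $M$ be its image.

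The group $\ev(M)$ is level-transitive on $T^{(n)}$ and contains a copy of $\rst_G(v)$. By Lemma~\ref{l:branch}(ii), $M$ is neither cyclic nor infinite dihedral. So, by the Kurosh subgroup theorem, either $M$ is a free product as required, or $M$ is conjugate into some $A_i$. In the second case $A_i$ is level-transitive. By \eqref{e:b}, the fundamental group of $\Theta_{n,i}$ is generated by closed paths of length at most $2b$. Hence some subgroup $B_n\le G$, generated by elements of length at most $2b$, fixes a vertex $u_n\in L_n$ and is level-transitive on $T_{u_n}$.

Suppose that this happens for every $n$. There are only finitely many possibilities for $B_n$, so one subgroup $B$ equals $B_n$ for all $n$ in an infinite set $I$. The vertices $u_n$, $n\in I$, are pairwise incomparable, because $B$ fixes no proper descendant of any of them. For $n\in I$ and $\ell\ge n$, some generator of $B$ has a non-trivial section at a vertex of $T_{u_n}\cap L_\ell$, since otherwise $B$ would not be transitive on $T_{u_n}\cap L_{\ell+1}$. So the total number of non-trivial sections of the generators of $B$ on level $\ell$ tends to infinity. This contradicts boundedness.
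\end{proof}

\begin{lemma}\label{l:betti}
The dimensions of the spaces $H^1(\Sigma_n;\FF_p)$ are unbounded.
\end{lemma}

\begin{proof}
Take $v\in L_n$ and $M=M_1\ast M_2$ as in Lemma~\ref{l:split}. The group $M$ acts level-transitively on $T^{(n)}$. Let $u$ be a vertex of $T^{(n)}$ on a level with $N$ vertices. Its stabiliser $M_u$ has index $N$ in $M$, and is a quotient of $V_{vu}$.

The quotient of the Bass--Serre tree of $M$ by $M_u$ is a graph of groups with $N$ edges and trivial edge groups. A vertex of type $i$ with trivial group has valency $|M_i|$. So at most $N/|M_1|+N/|M_2|\le5N/6$ vertices have trivial group. If there are $N_0$ vertices in all, then $M_u$ is the free product of the vertex groups and $N-N_0+1$ infinite cyclic groups. More than $N/6$ of these factors are non-trivial, and each of those maps onto $C_p$. Hence $\operatorname{Hom}(V_{vu},\FF_p)$ has dimension greater than $N/6$, and $N$ can be arbitrarily large.
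\end{proof}

\subsection{Flexibility of bounded groups}

\begin{proposition}\label{p:bounded}
A group $G$ as in Theorem~\ref{t:list} is $p$-flexible.
\end{proposition}

\begin{proof}
The group $\rst_G(n)$ has finite index, so it is not torsion-free. As $\cl G$ is pro-$p$, it has an element of order $p$. Hence so does one of its factors $\rst_G(v)$, and these factors are all conjugate. This proves (F2).

For (F1) we keep the notation above. By Lemma~\ref{l:betti}, choose $n$ with $\dim H^1(\Sigma_n;\FF_p)>2b$. Let $\Sigma_n^\circ$ be the graph formed by all vertices and all inactive edges of $\Sigma_n$. By \eqref{e:b}, the cellular cocycles that vanish on the edges of $\Theta_n$ represent a subspace of $H^1(\Sigma_n;\FF_p)$ of codimension at most $b$. The classes that restrict to zero on $\Sigma_n^\circ$ are represented by cocycles supported on active edges, so they form a subspace of dimension at most $b$. Hence there are a cocycle $f$ vanishing on the edges of $\Theta_n$, and a closed path $\gamma$ in $\Sigma_n^\circ$, such that $f(\gamma)=1$.

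Let $\gamma$ start at $v_0$. The orbit $\Omega$ of a regular point is dense, so it contains a point $v_0\omega$. Taking prefixes of length $n$ maps the Schreier graph on $\Omega$ to that on $L_n$. If an edge starts at a point $v\omega$, with $v\in L_n$ and this particular tail $\omega$, label it by the value of $f$ on its image. Label all other edges $0$. This defines a lift $\beta$ of $\pi$ to $C_p\wr G$.

Consider a closed path in $\Omega$ that spells a word of $\cP$. Its image bounds a $2$-cell. If the image has an active edge, then it lies in $\Theta_n$, and all labels along the path are $0$. If not, the tail is constant along the path, so the total label is either $0$ or the value of $f$ on the boundary of the cell, which is also $0$. Thus $\beta$ kills $\cP$.

Finally, $\gamma$ has no active edges, so it lifts to a closed path at $v_0\omega$ with total label $1$. Joining this path to $\xi$, we see that $\beta$ is full.
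\end{proof}

Theorem~\ref{t:list} follows from Proposition~\ref{p:bounded} and Theorem~\ref{t:criterion}. The corollary is the case $G=\Gri$, with the free group of rank $3$ as the finitely presented group. Here subexponential growth is intermediate by Gromov's polynomial growth theorem, since branch groups satisfy no law.

\subsection{The Hanoihedral groups}
Let $d\ge3$ be odd, and let $T$ be the tree of words over $X=\ZZ/d\ZZ$. The Hanoihedral group $D$ of \cite{GS23} is generated by involutions $a_i$, $i\in X$. The involution $a_i$ finds the first letter $x$ of a word that differs from $i$, if there is one, and replaces it by $2i-x$.

We use the following results of Garrido and \v{S}uni\'c \cite[Theorem 1 and Section 3]{GS23}, with their parity vectors written as polynomials. The group $D$ is a branch group, and $\rst_D(v)\cong D'$ for every vertex $v$ other than the root. There is a homomorphism $\exp$ from $D$ to the additive group of $\FF_2[t]/(t^d-1)$, with $\exp(a_i)=t^i$ and kernel $D'$. An automorphism $g$ that fixes the first level, and has sections $g_i\in D$ there, belongs to $D$ if and only if
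\begin{equation}\label{e:parity}
\sum_{i\in X}t^{-i}\exp(g_i)=\sum_{i\in X}t^{i}\exp(g_i)=0,
\end{equation}
and in that case $\exp(g)=\sum_i\exp(g_i)$.

\begin{proposition}\label{p:hanoi}
The group $D$ is $0$-flexible.
\end{proposition}

\begin{proof}
We use the marking by the $a_i$. Let $\cP$ be a finite set of relators, and let $k\ge1$ exceed all their lengths. Choose a point $\eta=0^k1\omega$ in the orbit $\Omega$ of a regular point, and for $y\in X$ put $B_y=X^ky\omega$.

Let $j\ge0$, let $x\ne y$ be letters and let $\omega'$ be an infinite word. With $i=(x+y)/2$, the generator $a_i$ exchanges $i^jx\omega'$ and $i^jy\omega'$. By induction on $j$, it follows that each $B_y$ spans a connected graph. It also follows that any two of the sets $B_y$ are joined by an edge. In particular they all lie in $\Omega$.

Give the label $1\in\ZZ$ to the $a_0$-edge that starts at $\eta$, the label $-1$ to the $a_0$-edge that starts at $a_0\eta\in B_{-1}$, and the label $0$ to all other edges. The total label of a path is the number of its $a_0^{\pm1}$-steps from $\eta$ to $a_0\eta$, minus the number of such steps in the opposite direction. There is a closed path that passes from $B_1$ to $B_{-1}$ by such a step, then to $B_0$, and then back to $B_1$, and otherwise stays within these three sets. Its label is $1$, so the corresponding lift to $\ZZ\wr D$ is full.

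Now take a closed path of length less than $k$ through $\eta$. Each generator changes at most one letter, so the path does not visit $i^k1\omega$ for any $i\ne0$. An edge between $B_1$ and its complement must be an $a_i$-edge at $i^k1\omega$ for some $i$. Hence the label of our path is the number of times it leaves $B_1$ minus the number of times it enters $B_1$, which is $0$. Paths that avoid $\eta$ have label $0$ too. So the lift kills $\cP$.
\end{proof}

\begin{lemma}\label{l:involution}
If $d\ge5$, then $D'$ contains an involution.
\end{lemma}

\begin{proof}
The element $x_k=a_{k+3}a_{k+4}a_{k+1}a_k$ fixes the first level. Its non-trivial sections there are $a_k$, $a_{k+1}$, $a_{k+4}$ and $a_{k+3}$, at the four distinct letters $k$, $k-1$, $k+2$ and $k+3$. So $x_k$ is an involution, and $\exp(x_k)=t^k(1+t)(1+t^3)$.

Let $g$ be the involution that fixes the first level and has sections $g_i=x_{2i}$. The two sums in \eqref{e:parity} and the sum $\sum_i\exp(g_i)$ are the expressions
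\[
(1+t)(1+t^3)\sum_{i\in X}t^{mi},\qquad m=1,3,2.
\]
For $m=1,2$ the last factor equals $\sum_it^i$, because $d$ is odd, so it is annihilated by $1+t$. For $m=3$ it is annihilated by $1+t^3$. Hence $g\in D$ and $\exp(g)=0$.
\end{proof}

Reducing the labels in Proposition~\ref{p:hanoi} modulo $2$ gives (F1) for $e=2$. For $d\ge5$, Lemma~\ref{l:involution} gives (F2). Together with Theorem~\ref{t:criterion}, this proves Theorem~\ref{t:hanoi}.

Theorem~\ref{t:list} leaves out virtually torsion-free groups, such as the Fabrykowski--Gupta group (see \cite{BGS03}). We do not know whether that group, or any finitely generated branch group, is profinitely rigid.

\end{document}
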